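\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\mypara}[1]{\medskip\noindent{\bf #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\side}{\mathrm{side}}
\newcommand{\bablp}{\textbf{LP-BB}}

\title{A Logarithmic Approximation and a Matching Integrality Gap\\ for Nonuniform Buy-at-Bulk Network Design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study nonuniform multicommodity buy-at-bulk network design with $r$ demand pairs. Chekuri and Jain proved that the natural LP relaxation has a polylogarithmic integrality gap. Gholami and Hajiaghayi recently lowered the bound to $O(\log^2 r/(\log\log r)^2)$. We show that the gap is $\Theta(\log r)$.

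The upper bound is a deterministic $O(\log r)$-approximation for arbitrary demands, with costs and lengths on both edges and vertices. It also gives an $(O(\log r),O(\log r))$ bicriteria approximation for hop-constrained Steiner forest. The lower bound needs only edge costs and a single source.

We also show that, with edge costs, a single source and unit demands, the problem has no $\log^{1-\eps}n$-approximation unless NP has quasi-polynomial time algorithms. The earlier hardness bounds were $\log^{1/2-\eps}n$ in general and $\Omega(\log\log n)$ for a single source.
\end{abstract}

\section{Introduction}
Many network design problems charge for a link in two ways: once for installing it, and again for the traffic it carries. Sharing links saves on the first charge, but the detours needed to share them increase the second. This paper concerns two standard models of this tradeoff. In both, the input is an undirected $n$-vertex graph $G=(V,E)$ with nonnegative \emph{costs} $c$ and \emph{lengths} $\ell$, and pairs $(s_i,t_i)$ for $i\in[r]$, where $r\ge2$. We write $\ell_F(u,v)$ for the length of a shortest $u$-$v$ path in a subgraph $F$. An instance is \emph{single-source} if all pairs have a common endpoint.

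\mypara{Buy-at-Bulk:} In nonuniform multicommodity buy-at-bulk (MC-BaB), pair $i$ has a demand $\delta(i)>0$, and we seek a subgraph $F$ minimizing
\[ c(F)+\sum_{i\in[r]}\delta(i)\,\ell_F(s_i,t_i). \]
Up to a constant factor, this captures routing with an arbitrary monotone subadditive cost function on each edge \cite{chks}. The basic version has costs and lengths only on edges. The node-weighted version allows them on vertices as well.

The first polylogarithmic ratio was $O(\log^4 r)$, due to Chekuri, Hajiaghayi, Kortsarz and Salavatipour \cite{chks}, who asked about the integrality gap of the natural LP. Chekuri and Jain \cite{cj} bounded the gap by $O(\log D\log^3 n\log r)$, where $D$ is the maximum demand. Gholami and Hajiaghayi \cite{gh} improved the ratio and the gap to $O(\log^2 r/(\log\log r)^2)$, also for node weights. They proved a lower bound of $\Omega(\log r/\log\log r)$ on the gap with edge costs.\footnote{The preprint \cite{gh} is also listed with ``Tight'' in place of ``Improved'' in its title. We quote the bounds stated in the text whose title appears in our bibliography.}

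\mypara{Hop-constrained network design:} In $h$-Hop Constrained Steiner Forest ($h$-HCSF), all edges have length $1$, and we seek a cheapest $F$ with $\ell_F(s_i,t_i)\le h$ for all $i$. An $(\alpha,\beta)$-approximation loses a factor $\alpha$ in the cost and a factor $\beta$ in the hop bound. Chekuri and Jain \cite{cj} obtained $(O(\log^2n\log r),O(\log^3n))$ with respect to the LP.

\subsection{Overview of Results}
Let $\opt_{LP}$ be the optimum value of the natural relaxation (Section~\ref{sec:prelim}).

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time $O(\log r)$-approximation for MC-BaB with respect to $\opt_{LP}$. This holds for arbitrary demands, with costs and lengths on both edges and vertices.
\end{theorem}

With node weights this ratio is optimal up to a constant factor unless $\mathrm{P}=\mathrm{NP}$, because the problem contains Set Cover \cite{kr,ds}. Our rounding bounds the length of each pair separately, which gives the next result.

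\begin{theorem}\label{thm:hop}
There is a deterministic $(O(\log r),O(\log r))$-approximation for $h$-HCSF with respect to $\opt_{LP}$. This extends to arbitrary lengths, node weights, and a separate length bound for each pair.
\end{theorem}

The Set Cover reduction does not apply when only edges have costs. We show that Theorem~\ref{thm:main} is nevertheless tight for the LP in that case, and nearly tight for all efficient algorithms.

\begin{theorem}\label{thm:gap}
For infinitely many $r$ there is a single-source instance, with costs and lengths only on edges and with $n=O(r^2)$, whose integrality gap is $\Omega(\log r)$.
\end{theorem}

\begin{theorem}\label{thm:hard}
Consider single-source instances with unit demands and with costs and lengths only on edges. For every fixed $\eps>0$, there is no polynomial-time $\log^{1-\eps}n$-approximation unless $\mathrm{NP}\subseteq\mathrm{DTIME}(N^{\mathrm{polylog}\,N})$. Under the Exponential Time Hypothesis (ETH), there is no polynomial-time $o(\log n/(\log\log n)^3)$-approximation. Both statements also hold with $r$ in place of $n$.
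\end{theorem}

Some questions remain. For edge costs, a factor of $(\log\log n)^3$ separates the algorithm from the hardness bound. The instances of Theorem~\ref{thm:gap} have $D=r^{\Theta(\log\log r)}$, and we do not improve the integrality gap lower bound of \cite{gh} for unit demands. We also do not treat the fault-tolerant and Set Connectivity variants in \cite{cj}. The latter contains Group Steiner Tree, so a logarithmic ratio is unlikely there \cite{hk}.

\subsection{Overview of Techniques}
The algorithm first gives each terminal a \emph{chain} of centers, one for each of $O(\log r)$ cost scales. The LP can pay for $O(1)$ connections per center at that center's scale. This step is a variant of the construction in \cite{gh}, which likewise orders the pairs by length and handles expensive vertices with a hitting set. Packing centers to pay for connections goes back to online Steiner forest \cite{bc}.

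In \cite{gh}, each scale has its own sparse graph on the centers. The length of a route is then the number of scales \emph{times} the stretch of these graphs. Our main idea is to build one spanner for all scales, in which the two quantities \emph{add}. We grow balls in the usual way \cite{ap}, but we cannot afford a shortest-path tree of a ball, because a cheap center may have an expensive parent edge. Instead, each center follows its shortest path only while the prices stay below a geometrically decreasing threshold, and then stops at a suitable center on the current chain. A potential function shows that the resulting routes are still short. To handle pairs with different lengths, we contract stars between length scales, as in the spanner construction of Le and Solomon \cite{ls}.

In both lower bounds, lengths serve only to prevent a terminal from taking shortcuts through terminals of later levels. This is the priority Steiner tree structure of \cite{cns}, which Chuzhoy, Gupta, Naor and Sinha \cite{cgns} used for hardness. Our gap instance has paths that pass the same terminal many times. The LP profits from every pass, while an integral solution profits only once. The hardness proof makes it hard to decide whether such repetitions can be avoided. It adapts the recursive composition of Label Cover due to Halperin and Krauthgamer \cite{hk}, with a partition gadget in the style of Lund and Yannakakis \cite{ly}.

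\subsection{Related Work}
\subsubsection{Buy-at-Bulk Network Design}
The uniform problem has an $O(\log n)$-approximation via tree embeddings \cite{aa,frt}. For the nonuniform single-source problem, Meyerson, Munagala and Plotkin \cite{mmp} gave an $O(\log r)$-approximation, and Chekuri, Khanna and Naor \cite{ckn} proved the same bound for the LP. Theorem~\ref{thm:gap} shows that their bound is tight. For MC-BaB, Charikar and Karagiozova \cite{ck} gave the first nontrivial ratio, and Kortsarz and Nutov \cite{kn} obtained $O(\log^3n)$ for polynomially bounded demands. With edge costs, the previous hardness bounds were $\log^{1/2-\eps}n$ for MC-BaB \cite{andrews} and $\Omega(\log\log n)$ for a single source \cite{cgns}.

\subsubsection{Hop-Constrained Network Design}
Theorem~\ref{thm:hop} matches the guarantee of Marathe et al.\ \cite{marathe} for Steiner trees. Recent multicommodity results use hop-constrained tree embeddings and oblivious routing \cite{hhz,filtser,ghz}. Filtser and Zuzic \cite{fz} have sharpened these tools, and with them the Set Connectivity and fault-tolerant bounds of \cite{cj}. Our algorithm uses no embeddings.

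\mypara{Organization:} Section~\ref{sec:prelim} describes the LP and Label Cover. Section~\ref{sec:alg} proves Theorems~\ref{thm:main} and~\ref{thm:hop}. Sections~\ref{sec:gap} and~\ref{sec:hard} prove Theorems~\ref{thm:gap} and~\ref{thm:hard}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Linear Programming Relaxation}
For the algorithm we subdivide every edge, so that all costs and lengths are on vertices. A solution is then a set of vertices, identified with the subgraph it induces. By attaching pendant vertices, we assume that the $2r$ terminals are distinct and have cost and length zero. Let $\calP_i$ be the set of simple $s_i$-$t_i$ paths. The relaxation \bablp\ is
\begin{align*}
\min\ & \sum_{v}c(v)x_v+\sum_{i\in[r]}\delta(i)\sum_{p\in\calP_i}\ell(p)f_p\\
\text{s.t. }& \sum_{p\in\calP_i}f_p=1 && \forall i\in[r],\\
& \sum_{p\in\calP_i:\,v\in p}f_p\le x_v && \forall i\in[r],\ v\in V,\\
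& x,f\ge0.
\end{align*}
For edge costs this is the relaxation in \cite{cj}. It has a compact flow formulation, so an optimal solution using polynomially many paths can be found in polynomial time. We write $c(x)=\sum_vc(v)x_v$ and $h_i=\sum_{p\in\calP_i}\ell(p)f_p$. The relaxation for $h$-HCSF minimizes $c(x)$ and allows only paths of length at most $h$.

\subsection{Label Cover}
An instance consists of a bipartite graph without isolated vertices, with sides $U_0,U_1$ and edge set $\calE$, and a label set $\Sigma$. For each edge $e$ and each end $v$ of $e$ there is a map $\pi_{e,v}:\Sigma\to\mathbb F_2^d$. A labeling $\sigma:U_0\cup U_1\to\Sigma$ \emph{satisfies} $e=vv'$ if $\pi_{e,v}(\sigma(v))=\pi_{e,v'}(\sigma(v'))$. We use the PCP theorem with parallel repetition in the following form.

\begin{lemma}[\cite{almss,raz}]\label{lem:lc}
Given a 3SAT formula of size $N$ and an integer $m\ge2$, one can construct in time $N^{O(\log m)}$ a Label Cover instance with $|\calE|,|\Sigma|,2^d\le N^{O(\log m)}$ such that the following holds. If the formula is satisfiable, some labeling satisfies every edge. Otherwise, every labeling satisfies at most a $1/(2m)$ fraction of the edges.
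\end{lemma}

\section{A Logarithmic Approximation via Chains of Centers}\label{sec:alg}
This section proves the following lemma, from which Theorems~\ref{thm:main} and~\ref{thm:hop} follow.

\begin{lemma}\label{lem:round}
Given a feasible solution $(x,f)$ of \bablp, one can find in deterministic polynomial time a set $F$ with $c(F)\le O(\log r)\,c(x)$ and $\ell_F(s_i,t_i)\le O(\log r)\,h_i$ for every $i\in[r]$.
\end{lemma}

If $c(x)=0$, the support of $x$ is such a set, so assume $c(x)>0$. Round each positive $h_i$ up to an integer power of $8$. If $h_i=0$, replace it by a power of $8$ so small that the bound $O(\log r)h_i$ is below every positive length. From now on, $h_i$ denotes the new value.

\subsection{Choosing the Centers}
Call $p\in\calP_i$ \emph{short} if $f_p>0$ and $\ell(p)\le2h_i$. By Markov's inequality, the short paths of a pair carry flow at least $1/2$. Since $\sum_{p\in\calP_i}c(p)f_p\le c(x)$, one of them costs at most $2c(x)$.

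Let $\rho_j=2^jc(x)/r$. A pair is \emph{cheap} if it has a short path of cost at most $\rho_1$. For any other pair $i$, let $J_i$ be the largest $j$ such that all of its short paths cost more than $\rho_j$. Then $1\le J_i\le\log_2(2r)$, and some short path costs at most $2\rho_{J_i}$.

\begin{lemma}\label{lem:centers}
One can compute a set $F_0\subseteq V$ and sets of \emph{centers} $N_0,N_1,\ldots\subseteq F_0$ with these properties.
\begin{enumerate}
\item $c(F_0)+\sum_j\rho_j|N_j|\le O(\log r)\,c(x)$, and $F_0$ contains a short path of each cheap pair.
\item For each other pair $i$, each $u\in\{s_i,t_i\}$ and each $0\le j\le J_i$, we obtain a center $b_j(u)\in N_j$ and a walk from $u$ to $b_j(u)$, called an \emph{arm}. The arm has length at most $6h_i$, and its vertices outside $F_0$ cost at most $5\rho_j$ in total.
\item $b_0(u)=u$, and $b_{J_i}(s_i)=b_{J_i}(t_i)$.
\end{enumerate}
\end{lemma}
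\begin{proof}
Put all terminals in $F_0$, together with a cheapest short path of each cheap pair. This costs at most $r\rho_1=2c(x)$. Let $N_0$ be the set of terminals, so $\rho_0|N_0|=2c(x)$, and let $b_0(u)=u$.

Fix a terminal $u$ of a pair $i$ that is not cheap, and fix $1\le j\le J_i$. On each short path of the pair, start at $u$ and take the shortest prefix of cost more than $\rho_j$. Let $B_j(u)$ be the union of these prefixes. Each $v\in B_j(u)$ is reached from $u$ by a path of length at most $2h_i$ whose cost, excluding $v$, is at most $\rho_j$. The values $\min\{c(v),\rho_j\}$ sum to at least $\rho_j$ along each prefix, so the LP constraints give
\[ \sum_{v\in B_j(u)}\min\{c(v),\rho_j\}\,x_v\ \ge\ \rho_j/2. \]
Let $B_j^+(u)$ consist of the vertices of $B_j(u)$ with cost more than $\rho_j$, and let $B_j^-(u)$ be the rest. Call $(u,j)$ \emph{heavy} if $\sum_{v\in B_j^+(u)}x_v\ge1/4$, and \emph{light} otherwise. In the light case, $\sum_{v\in B_j^-(u)}c(v)x_v\ge\rho_j/4$.

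\emph{Heavy case.} The vector $4x$ is a fractional hitting set for the $O(r\log r)$ sets $B_j^+(u)$ with $(u,j)$ heavy. The greedy algorithm \cite{chvatal} finds a hitting set $Y$ with $c(Y)\le O(\log r)c(x)$. Add $Y$ to $F_0$. Choose $b_j(u)\in Y\cap B_j^+(u)$ and put it in $N_j$. Its arm is the prefix that reaches it. A vertex $y\in Y$ enters $N_j$ in this way only if $\rho_j<c(y)$. So these centers contribute at most $2c(Y)$ to $\sum_j\rho_j|N_j|$.

\emph{Light case.} Fix $j$, and scan the terminals $u$ with $(u,j)$ light in nondecreasing order of $h_i$. If $B_j^-(u)$ is disjoint from $B_j^-(u')$ for every previously accepted $u'$, accept $u$, put it in $N_j$, and set $b_j(u)=u$. Otherwise, take an accepted $u'$ and a vertex $v\in B_j^-(u)\cap B_j^-(u')$, and set $b_j(u)=u'$. The arm goes from $u$ through $v$ to $u'$. It costs at most $3\rho_j$, and by the scanning order its length is at most $4h_i$. The accepted terminals have disjoint sets, so there are at most $4c(x)/\rho_j$ of them. They contribute at most $4c(x)$ for each of the $O(\log r)$ values of $j$.

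Finally, redefine $b_{J_i}(t_i)$ to be $b_{J_i}(s_i)$. Its arm follows a cheapest short path from $t_i$ to $s_i$ and then the arm of $s_i$. It costs at most $5\rho_{J_i}$ outside $F_0$ and has length at most $6h_i$.
\end{proof}

\subsection{One Spanner for All Cost Scales}
We state the main step abstractly. A \emph{chain} is a finite sequence of \emph{nodes}, with positions numbered from $0$. A node may occur more than once. Fix a nonempty finite family of chains. The \emph{level} $\lambda(a)$ of a node $a$ is the highest position it occupies in any chain, and its \emph{weight} is $w(a)=2^{\lambda(a)}$. A \emph{link} is specified by a chain and two positions $j,j'$ in it. It joins the nodes in these positions and has \emph{price} $2^{\max\{j,j'\}}$.

\begin{lemma}\label{lem:spanner}
Let $W$ be the total weight of the nodes, and let $L=\log_2W$. One can find in polynomial time a set of links of total price at most $8W$ such that any two nodes on a common chain are joined by a walk of at most $6L+4$ of these links.
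\end{lemma}
\begin{proof}
We repeat the following step until no chains remain. Levels and weights always refer to the original family.

\emph{Growing a ball.} Pick a node $z$ on a remaining chain. Let $S_0=\{z\}$, and let $S_{k+1}$ be the set of all nodes on remaining chains that meet $S_k$. Take the least $k$ with $w(S_{k+1})\le2w(S_k)$. Then $2^k\le w(S_k)\le W$, so $k\le L$. Let $\mathcal C$ be the family of remaining chains that meet $S_k$. Their nodes form the set $S=S_{k+1}$.

We will choose links of total price at most $4w(S)$ that join every node of $S$ to $z$ within $3L+2$ links. We then delete $\mathcal C$. After that no node of $S_k$ lies on a remaining chain, so the sets $S_k$ from different steps are disjoint. The total price is therefore at most $8W$. Any two nodes on a chain of $\mathcal C$ are joined through $z$, which gives the lemma.

\emph{Choosing parents.} For $a\in S$, let $d(a)$ be the least $q$ with $a\in S_q$. Nodes on a common chain of $\mathcal C$ have $d$-values that differ by at most one. Fix $a\ne z$ and write $j=\lambda(a)$. There is a sequence $a=a_0,a_1,\ldots,a_{d(a)}=z$ with $d(a_q)=d(a)-q$, in which consecutive nodes share a chain of $\mathcal C$. Let $t\ge1$ be the first index such that
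\[ a_t=z\qquad\text{or}\qquad\lambda(a_t)\ge j-t+2. \]
Then $\lambda(a_q)\le j-q+1$ for $0\le q<t$. In particular, $j-t+2\ge\lambda(a_{t-1})\ge0$.

Take a chain $C\in\mathcal C$ that contains $a_{t-1}$ and $a_t$. If $a_t$ occupies a position at most $j-t+2$ in $C$, let $a'=a_t$. Otherwise, let $a'$ be the node in position $j-t+2$ of $C$. We call $a'$ the \emph{parent} of $a$, and we choose $t$ links along
\[ a_0,\ a_1,\ \ldots,\ a_{t-1},\ a'. \]
By the bounds on the levels and the choice of $a'$, the $q$-th link can be taken with price at most $2^{j-q+2}$. These prices sum to at most $4w(a)$, as required.

\emph{Bounding the number of links.} Define
\[ \Phi(a)=2d(a)+L-\lambda(a). \]
Since $0\le\lambda(a)\le L$ and $d(a)\le L+1$, we have $d(a)\le\Phi(a)\le3L+2$. If $a'=z$, then $a$ reaches $z$ in $t\le d(a)\le\Phi(a)$ links. Otherwise $\lambda(a')\ge j-t+2$. Also $d(a')\le d(a)-t+1$, because $a'$ and $a_t$ both lie on $C$. Hence
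\[ \Phi(a')\ \le\ 2(d(a)-t+1)+L-(j-t+2)\ =\ \Phi(a)-t. \]
By induction on $\Phi$, following parents takes $a$ to $z$ within $\Phi(a)$ links.
\end{proof}

\subsection{Handling All Length Scales}
The algorithm has one \emph{phase} for each value $h$ among the $h_i$. A center can take part in many phases, and we cannot pay for it each time. We therefore maintain a partition of the centers into \emph{clusters}, and charge each phase to a decrease in
\[ \Psi=\sum_{\text{clusters }A}2^{\rk(A)},\qquad\text{where }\rk(A)=\max\{j:A\cap N_j\ne\emptyset\}. \]
Initially each center is its own cluster. By Lemma~\ref{lem:centers}, the initial value $\Psi_0$ satisfies $\rho_0\Psi_0\le O(\log r)c(x)$. Equivalently, $\Psi_0=O(r\log r)$.

\begin{algorithm}[ht]
\caption{Rounding \bablp}\label{alg:main}
\begin{algorithmic}
\State $F\gets F_0$, and make each center a cluster
\For{each value $h$ among the $h_i$, in increasing order}
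  \State Form the chains of the pairs with $h_i=h$ that are not cheap
  \State Buy the links given by Lemma~\ref{lem:spanner}
  \State Merge each selected node with its partner, and buy the link between them
\EndFor
\State \Return $F$
\end{algorithmic}
\end{algorithm}

\mypara{Forming chains:} The nodes are the current clusters. For a pair $i$ of this phase, let $Z_i$ be the cluster containing $b_{J_i}(s_i)=b_{J_i}(t_i)$. For $u\in\{s_i,t_i\}$, list the clusters containing $b_0(u),b_1(u),\ldots$, and stop at the first occurrence of $Z_i$. This is the chain of $u$. If $u\in Z_i$, we omit it. Thus every chain has at least two positions, and its last two nodes are different. A phase with no chains does nothing.

To \emph{buy} the link between positions $j$ and $j'$ of this chain, add the arms from $u$ to $b_j(u)$ and $b_{j'}(u)$ to $F$. This joins the two clusters by a walk of length at most $12h$, and costs at most $10\rho_0$ times the price of the link. A cluster in position $j$ has rank at least $j$. So $\lambda(A)\le\rk(A)$, and the total weight $W$ in the phase is at most $\Psi_0$.

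\mypara{Merging clusters:} For each node $A$, fix a chain in which it has position $\lambda(A)$. If this position is not the last, the \emph{partner} of $A$ is the next node. It differs from $A$ by the definition of $\lambda(A)$. If the position is the last, the partner is the previous node, which also differs from $A$. In both cases the partner has rank at least $\lambda(A)-1$, and the link to it has price at most $2w(A)$.

We \emph{select} nodes of total weight at least $W/4$ so that no selected node has a selected partner. To do so, take a uniformly random subset $X$ of the nodes, and select the members of $X$ whose partners are outside $X$. The expected selected weight is $W/4$, and the method of conditional expectations makes the choice deterministic. The selected nodes are the leaves of disjoint stars whose middle nodes are their partners. Each star becomes one cluster.

\begin{claim}\label{clm:cost}
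A phase with total weight $W$ costs at most $100\rho_0W$ and decreases $\Psi$ by at least $W/8$.
\end{claim}
\begin{proof}
The links from Lemma~\ref{lem:spanner} have total price at most $8W$, and those to partners have total price at most $2W$. This gives the cost bound.

Merging a star removes from $\Psi$ the terms of all its nodes except one of largest rank. If that one is the middle node, the decrease is at least the weight of the leaves. If it is a leaf $A$, the term of the middle node is removed instead, and this term is at least $w(A)/2$. In either case the decrease is at least half the weight of the leaves.
\end{proof}

\begin{claim}\label{clm:diam}
At the start of the phase for $h$, any two distinct centers in a cluster are joined in $F$ by a walk of length at most $5h$.
\end{claim}
\begin{proof}
This holds initially. A walk in a merged star passes through at most three old clusters and two links. Its length is at most $15h+24h\le5\cdot8h$, and the next phase has a value of at least $8h$.
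\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
By Claim~\ref{clm:cost}, Algorithm~\ref{alg:main} returns a set of cost at most $c(F_0)+800\rho_0\Psi_0\le O(\log r)c(x)$. A cheap pair has a path of length at most $2h_i$ in $F_0$.

Consider any other pair $i$ in its phase. Since $W\le\Psi_0=O(r\log r)$, Lemma~\ref{lem:spanner} joins the clusters of $s_i$ and $t_i$ to $Z_i$ by $O(\log r)$ bought links each. Every link has length at most $12h_i$. By Claim~\ref{clm:diam}, crossing a cluster adds at most $5h_i$. So $\ell_F(s_i,t_i)\le O(\log r)h_i$. There are at most $r$ phases, and each takes polynomial time.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:hop}]
For MC-BaB, apply Lemma~\ref{lem:round} to an optimal solution of \bablp. For the length-constrained problem, minimize $c(x)$ subject to the constraints of \bablp\ and the requirement that each pair's average path length is at most its bound. This LP has a compact formulation, and its optimum is at most $\opt_{LP}$. Apply Lemma~\ref{lem:round} to its solution.
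\end{proof}

\section{A Matching Integrality Gap with Edge Costs}\label{sec:gap}
In this section and the next, costs and lengths are on edges. Demands may be fractional, since scaling all costs and demands by the same number does not change any ratio.

\mypara{Construction:} Fix $m\ge2$. For each $z\in\{0,1\}^m$, create a path $P_z$ with $2^m$ edges, each of cost $2^{-m}$ and length zero. Identify its vertices with the multiples of $2^{-m}$ in $[0,1]$. For each binary string $a$ with $|a|\le m$, create a vertex $u_a$. The source is $u_\emptyset$, and it is joined to both ends of every $P_z$. For $|a|=j\ge1$, the vertex $u_a$ is a terminal of \emph{level} $j$, with demand $2^{-j}m^{-j-1}$ to the source. It is joined to all odd multiples of $2^{-j}$ on every $P_z$ such that $z$ extends $a$.

The edges at $u_a$ are \emph{attachments} of level $|a|$. They have cost zero and length $m^{|a|}$. Every vertex of a path $P_z$ has exactly one attachment. There are $r=2^{m+1}-2$ terminals, and $n=O(r^2)$.

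\begin{lemma}\label{lem:gaplp}
$\opt_{LP}\le4$.
\end{lemma}
\begin{proof}
Set $x_e=2^{-m}$ on the paths and $x_e=1$ on the attachments. Then $c(x)=1$. Fix a terminal $u_a$ of level $j$. Let $G_a$ consist of the paths and the attachments of those $u_b$ for which $b$ is a prefix of $a$.

Consider a cut of $G_a$ with $u_a$ inside and the source outside. Let $b$ be the shortest prefix of $a$ with $u_b$ inside. There are $2^{m-|b|}$ paths $P_z$ with $z$ extending $b$. Divide each at the multiples of $2^{-|b|}$, which gives $2^m$ edge-disjoint intervals in total. Each interval has one end attached to $u_b$. Its other end is attached to $u_{b'}$ for a shorter prefix $b'$, and $u_{b'}$ is outside. So the cut contains either an attachment or an edge from every interval, and its capacity is at least $1$.

Hence $x$ supports a unit flow from $u_a$ to the source in $G_a$. Every simple path in this flow has length at most $m^j+2\sum_{q<j}m^q\le3m^j$. The routing cost is at most $\sum_{j=1}^m2^j\cdot2^{-j}m^{-j-1}\cdot3m^j=3$.
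\end{proof}

\begin{lemma}\label{lem:gapint}
Every integral solution has value at least $m/2$.
\end{lemma}
\begin{proof}
Take a solution $F$ and a simple shortest route for each terminal. Suppose the route of a level-$j$ terminal $u_a$ uses an attachment of level above $j$. Then its routing cost is at least $2^{-j}$. In this case, add to $F$ an interval of cost $2^{-j}$ on some $P_z$ with $z$ extending $a$. Let $F'$ be the result of all these additions. Then $c(F')$ is at most the value of the solution.

If the route of $u_a$ uses no such attachment, it enters some $P_z$ with $z$ extending $a$ at an odd multiple of $2^{-j}$. It cannot leave $P_z$ before reaching another multiple of $2^{-j}$.

Let $y_z=c(F'\cap P_z)$. In both cases, some extension $z$ of $a$ has $y_z\ge2^{-j}$. Thus for each $j\in[m]$, at least $2^j$ strings $z$ have $y_z\ge2^{-j}$. Since $y_z\ge\sum_{j=1}^m2^{-j-1}\mathbf 1[y_z\ge2^{-j}]$, we get $c(F')\ge\sum_{j=1}^m2^{-j-1}2^j=m/2$.
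\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By Lemmas~\ref{lem:gaplp} and~\ref{lem:gapint}, the gap is at least $m/8=\Omega(\log r)$.
\end{proof}

\section{Hardness of Approximation with Edge Costs}\label{sec:hard}
\subsection{The Reduction}
Take the Label Cover instance from Lemma~\ref{lem:lc} with parameter $m$. We may assume that each edge is satisfied by some labeling, since otherwise the formula is unsatisfiable. Let $\side(v)\in\mathbb F_2$ indicate the side containing $v$, and let $K=2|\calE|2^d$.

\mypara{Pieces and blocks:} We define series-parallel graphs with two ends. A \emph{piece of depth $m$} is one edge of cost $(2K)^{-m}$ and length zero. A \emph{block of depth $j$} consists of two pieces of depth $j$ in series. Their common vertex is the \emph{midpoint} of the block. For $0\le j<m$, a \emph{piece of depth $j$} is built as follows.
\begin{enumerate}
\item For each vertex $v$ and label $\sigma$, form a \emph{branch}. It consists of blocks of depth $j+1$ in series, one for each pair $(e,\omega)$ with $v\in e\in\calE$ and $\omega\in\mathbb F_2^d$. We index this block by $(v,\sigma,e,\omega)$.
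\item For each $v$, put its $|\Sigma|$ branches in parallel.
\item Put the resulting graphs, one for each $v$, in series.
\end{enumerate}
A simple path across such a piece chooses a labeling and passes through $K$ blocks of depth $j+1$. By induction, it costs $(2K)^{-j}$. Our graph is one piece of depth $0$, and one of its ends is the source.

\mypara{Types and terminals:} The piece of depth $0$ has the empty \emph{type}. In a piece of type $\tau$, the block $(v,\sigma,e,\omega)$ receives the \emph{name}
\[ (\tau,e,\omega,\beta),\qquad\text{where }\beta=\side(v)+\langle\omega,\pi_{e,v}(\sigma)\rangle\in\mathbb F_2. \]
Its two pieces have types $(\tau,e,\omega,\beta,1)$ and $(\tau,e,\omega,\beta,2)$. If a labeling satisfies $e$, the two ends of $e$ give different values of $\beta$. So all possible names occur. At depth $j\ge1$ there are $(2K)^j$ types and $(2K)^j/2$ names.

For each name at depth $j$, create a terminal of level $j$ with demand $(2K)^{-j}m^{-j-1}$ to the source. Join it to the midpoint of every block with that name, by an attachment of level $j$, cost zero and length $m^j$. Different blocks have different midpoints.

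\subsection{Completeness and Soundness}
\begin{lemma}\label{lem:yes}
If the formula is satisfiable, there is a solution of value at most $3/2$.
\end{lemma}
\begin{proof}
Buy the path across the whole graph that uses a satisfying labeling in every piece. It costs $1$. Within each piece it crosses, and for each $(e,\omega)$, it visits blocks with both values of $\beta$. By induction on the depth, it visits a block of every name. So each terminal reaches this path by one attachment. The routing cost is $\sum_{j=1}^m\frac12(2K)^j\cdot(2K)^{-j}m^{-j-1}\cdot m^j=1/2$.
\end{proof}

Now suppose the formula is unsatisfiable. Take a solution $F$ and a simple shortest route for each terminal. If a level-$j$ terminal uses an attachment of level above $j$, its routing cost is at least $(2K)^{-j}$. For each such terminal, add to $F$ a path across one piece of a block with its name. The resulting set $F'$ costs at most the value of the solution.

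Call a piece \emph{crossed} if $F'$ contains a path between its ends that stays inside the piece. Let $y(\tau)$ be the number of crossed pieces of type $\tau$. Choose a uniformly random type $\tau_m$ of depth $m$, let $\tau_j$ be its prefix of depth $j$, and put $y_j=y(\tau_j)$. Pieces of depth $m$ are edges, so
\begin{equation}\label{eq:cost}
\E[y_m]=c(F').
\end{equation}

\begin{claim}\label{clm:alive}
$\Pr[y_j\ge1]\ge1/2$ for $1\le j\le m$.
\end{claim}
\begin{proof}
Each name corresponds to two types, so it suffices to find a crossed piece in some block of each name. If we added a path for the name's terminal, we are done. Otherwise its route uses no attachment of level above $j$. The route first reaches the midpoint of a block with this name and then enters one of the two pieces. All attachments at interior vertices of that piece have level above $j$, and the source is not an interior vertex. Since the route is simple, it crosses the piece.
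\end{proof}

\begin{claim}\label{clm:var}
Condition on $\tau_j$ for some $j<m$, and let $y=y_j$. There is a random variable $Y$ with $0\le Y\le\min\{2y,y_{j+1}\}$ and $\E[Y]=y$. If $y\le m$, then also $\mathrm{Var}[Y]\ge y/4$.
\end{claim}
\begin{proof}
Fix a crossing path in each crossed piece of type $\tau_j$, and let $\sigma_1,\ldots,\sigma_y$ be the labelings these paths choose. The type $\tau_{j+1}$ extends $\tau_j$ by independent uniform choices of $e$, $\omega$, $\beta$ and an index in $\{1,2\}$. For $t\in[y]$ and $v\in e$, put
\[ \beta_{t,v}=\side(v)+\langle\omega,\pi_{e,v}(\sigma_t(v))\rangle. \]
Let $Y$ count the pairs $(t,v)$ with $\beta_{t,v}=\beta$. These pairs give distinct crossed pieces of type $\tau_{j+1}$, so $Y\le y_{j+1}$. Clearly $Y\le2y$. We have
\[ Y=y+\tfrac12(-1)^\beta X,\qquad\text{where }X=\sum_{t,v}(-1)^{\beta_{t,v}}. \]
Hence $\E[Y]=y$ and $\mathrm{Var}[Y]=\E[X^2]/4$.

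Expand $X^2$ and average over $\omega$. The term for $(t,v)$ and $(t',v')$ vanishes unless $\pi_{e,v}(\sigma_t(v))=\pi_{e,v'}(\sigma_{t'}(v'))$. In that case it equals $1$ if $v=v'$, and $-1$ otherwise. The terms with $v=v'$ sum to at least $2y$. A negative term means that $e$ is satisfied by the labeling that uses $\sigma_t$ on the side of $v$ and $\sigma_{t'}$ on the other side. For a random $e$ this has probability at most $1/(2m)$. Thus $\E[X^2]\ge2y-2y^2/(2m)\ge y$ when $y\le m$.
\end{proof}

\begin{lemma}\label{lem:no}
If the formula is unsatisfiable, every solution has value $\Omega(m/\log m)$.
\end{lemma}
\begin{proof}
We may assume $c(F')\le m/4$. By Claim~\ref{clm:var} and \eqref{eq:cost}, $\E[y_j]\le\E[y_m]\le m/4$. Markov's inequality and Claim~\ref{clm:alive} then give $\Pr[1\le y_j\le m]\ge1/4$ for $j\ge1$.

Define
\[ \psi(y)=\int_0^y\ln\bigl(1+\min\{s,2m\}\bigr)\,ds. \]
This function is nonnegative, nondecreasing and convex, and $\psi(y)\le y\ln(1+2m)$. In the setting of Claim~\ref{clm:var}, Jensen's inequality gives $\E[\psi(Y)]\ge\psi(y)$. If $1\le y\le m$, then $\psi''\ge1/(1+2y)\ge1/(3y)$ on $(0,2y)$, and Taylor's theorem gives
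\[ \E[\psi(Y)]\ \ge\ \psi(y)+\frac{\mathrm{Var}[Y]}{6y}\ \ge\ \psi(y)+\frac1{24}. \]
Since $y_{j+1}\ge Y$, it follows that $\E[\psi(y_{j+1})]\ge\E[\psi(y_j)]+1/96$ for $1\le j<m$. Summing and using \eqref{eq:cost},
\[ c(F')\ln(1+2m)\ \ge\ \E[\psi(y_m)]\ \ge\ \frac{m-1}{96}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Multiply all costs and demands by $(2K)^mm^{m+1}$. A level-$j$ terminal now has integer demand $(2Km)^{m-j}$. Replace this demand by that many unit-demand terminals, joined to the old terminal by edges of cost and length zero. This does not change the optimum. The final instance has $r\le n$, and its size and construction time are at most
\[ (K|\Sigma|m)^{O(m)}=\exp\bigl(O(m\log m\log N)\bigr). \]
By Lemmas~\ref{lem:yes} and~\ref{lem:no}, an approximation with ratio $o(m/\log m)$ decides the formula.

For the first statement, take $m=\lceil\log N\rceil^{\lceil2/\eps\rceil}$. The size is quasi-polynomial in $N$, and $\log^{1-\eps}n=o(m/\log m)$.

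For the second, take $m=\lceil\sqrt N\rceil$. Then $\log n=O(m\log^2m)$, so $\log n/(\log\log n)^3=O(m/\log m)$. The formula would be decided in time $\exp(O(\sqrt N\log^2N))$, contradicting ETH \cite{ipz}.
\end{proof}

\end{document}
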